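\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate]{label=\upshape(\alph*)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\fl}{fl}

\title{The Limits of High Relative Accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many computations with products of bidiagonal matrices can be done to high
relative accuracy because they can be arranged to avoid cancellation.
We determine what accuracy is attainable for a general algebraic problem in the
standard model of floating-point arithmetic.
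We show that the worst-case error of every algorithm is bounded below by the
sensitivity of the answer to relative perturbations in the gaps between the
moduli of the data.
Using resolution of singularities, we show that every rational function has a
finite algorithm that attains this bound at every input, up to a constant factor
in the unit roundoff $u$ and an additive $O(u)$ term.
We solve the problem of Demmel, Dumitriu, and Holtz of deciding whether a
polynomial can be evaluated accurately on $\R^n$, and we prove their conjecture
that branching is sometimes essential.
When division and roots are available we obtain a decision procedure for any
semialgebraic function, on any semialgebraic domain, with any finite library of
polynomial black-box operations.
We also characterize the parametrized matrices, and the sign patterns of
bidiagonal products, whose singular values can be computed accurately.
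\end{abstract}

\section{Introduction}

The standard model of floating-point arithmetic \cite[sec.~2.2]{high02},
\begin{equation}\label{model}
  \fl(a \mathbin{\mathrm{op}} b) = (a \mathbin{\mathrm{op}} b)(1+\delta),
  \qquad |\delta|\le u,
\end{equation}
underlies most rounding error analysis.
For some problems it guarantees a small relative error for every input, however
large the usual condition number.
Higham \cite{high23} shows this for the norm of the inverse of a totally
nonnegative matrix given by its bidiagonal factors, and Koev \cite{koev05} shows
it for the eigenvalues and singular values.
In both cases the reason is that nothing cancels.
More generally, a formula is accurate if it has \emph{no inaccurate cancellation}
(NIC), meaning that numbers of the same sign are subtracted only when they are
input data \cite{ddhk08}.
But when no such formula is known it has been hard to tell whether an accurate
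algorithm is impossible or has merely not been found.

We show that the attainable accuracy is governed by the sensitivity of the answer
to relative perturbations in the \emph{gaps} of the data $x\in\R^n$, which are the
differences between consecutive members of the set $\{0,|x_1|,\dots,|x_n|\}$.
We obtain the following results.
\begin{itemize}
\item
No algorithm, however many steps it takes, can guarantee an error appreciably
smaller than the change in the answer caused by relative perturbations of size
$u/3$ in the gaps (Theorem~\ref{thm.lower}).

\item
Every polynomial map has a finite algorithm that is stable in the mixed
forward--backward sense, componentwise and with respect to the gaps
(Theorem~\ref{thm.stable}).
Hence every rational function has an algorithm that is essentially as accurate as
any other, at every input (Theorem~\ref{thm.optimal}). This is our main result.

\item
It is decidable whether a polynomial can be evaluated accurately on $\R^n$ using
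$+$, $-$, and $\times$, with or without branching
(Theorems~\ref{thm.poly} and~\ref{thm.nobranch}), and the two cases differ
(Corollary~\ref{cor.robinson}).
A polynomial that has any accurate algorithm on $\R^n$ has one that satisfies NIC.

\item
Accurate computability is decidable for semialgebraic functions on semialgebraic
domains, with any finite library of extra polynomial operations
(Theorem~\ref{thm.library}).

\item
The singular values of a polynomially parametrized matrix can be computed
accurately exactly when its compound matrices suffer only bounded cancellation in
norm (Theorem~\ref{thm.svd}).
For a product of bidiagonal matrices with prescribed signs, there must be no
cancellation in any minor (Theorem~\ref{thm.bidiag}).
\end{itemize}

Three lines of earlier work are close to ours.

\emph{Accurate polynomial evaluation.}
Demmel, Dumitriu, and Holtz \cite{ddh06} ask for a procedure that decides whether
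a polynomial has an accurate algorithm.
They show that its zero set must be a union of intersections of the hyperplanes
$x_i=0$ and $x_i=\pm x_j$, they extend this necessary condition to black-box
operations, and they solve the problem for $+$, $-$, and $\times$ on $\mathbb{C}^n$.
On $\R^n$ they relate a polynomial to its dominant terms, but do not reach a
decision procedure, and we know of no later one.
Their algorithm for the Motzkin polynomial, which branches and then expands in
differences of the inputs, is the prototype of the one in Theorem~\ref{thm.poly}.

\emph{Structured matrices.}
Accurate singular values can be computed for bidiagonal matrices \cite{deka90},
acyclic matrices \cite{degr93}, and many other classes \cite{dges99}, \cite{koev05}.
The survey \cite{ddhk08} observes that an NIC formula yields a structured
condition number controlled by the relative gaps in the data.
Theorem~\ref{thm.lower} draws a conclusion of this kind from an arbitrary algorithm.

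\emph{Stability.}
Mixed forward--backward stability is a classical notion \cite[sec.~1.5]{high02}.
Beltr\'an, Noferini, and Vannieuwenhoven \cite{bnv21} formalize it in a relative
error metric and give conditions under which forward stable algorithms can be
composed. We are not aware of an earlier general existence theorem for stable
algorithms in the model \eqref{model}.

Our results concern what can be guaranteed from \eqref{model} alone.
IEEE arithmetic has further properties, on which compensated summation relies, for
example; operations made accurate by such means can be treated as black boxes.
We make no claim about efficiency, and we do not estimate the constants in our
upper bounds.

We measure relative error by Olver's distance \cite{olve78},
\[
  \rho(a,b)=\inf\{\,|t| : a=b\,\eu^{t}\,\},
\]
which is infinite unless $a$ and $b$ have the same sign or are both zero.
For vectors, $\rho$ is the maximum over the components.
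Accordingly, we write the factor $1+\delta$ in \eqref{model} as $\eu^\delta$, with
$|\delta|\le u$. For $u\le1/2$ each form implies the other with $u$ doubled.

An \emph{algorithm} receives $x\in\R^n$ exactly.
It may add, subtract, multiply, or divide stored numbers, take a $k$th root of a
nonnegative stored number, or generate a real constant, and each result is
multiplied by its own factor $\eu^\delta$.
Negation and comparison are exact, and the outputs are stored numbers.
The next step depends only on the outcomes of earlier comparisons, so an algorithm
is a tree. The tree may be infinite, which allows for loops; otherwise the
algorithm is \emph{finite}.
A \emph{$u$-run} is an execution with all $|\delta|\le u$.
Given $f\colon D\to\R^m$, where $D\subseteq\R^n$, we define
\[
  \err(x,u)=\sup\{\,\rho(\wh f,f(x)) : \wh f \text{ is the output of a $u$-run on $x$}\,\},
\]
with $\err(x,u)=\infty$ if some $u$-run fails to terminate or attempts an undefined
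operation.
We say that $f$ is \emph{accurately computable} on $D$ if for every $\eta>0$ there
are an algorithm and a $u>0$ such that $\err(x,u)\le\eta$ for all $x\in D$.
Constants, including those implied by $O(u)$, never depend on the input or on the
rounding errors.

We use standard facts about semialgebraic sets: quantifier elimination and Tarski's
decision procedure, polynomial growth of semialgebraic functions of one variable
\cite{bcr98}, and the existence of semialgebraic choice functions
\cite[Chap.~6]{drie98}.
We also need the following bound, in which $\one$ is the vector of ones.
It holds because interpolation on a grid expresses each coefficient as a fixed
linear combination of values.

\begin{lemma}\label{lem.coeff}
Let $g(t)=\sum_\alpha g_\alpha t^\alpha$ be a polynomial of degree at most $\nu$ in
$k$ variables, with coefficients in a normed space, and let $\gamma>0$. Then
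\[
  \sum_\alpha\|g_\alpha\|\le C\max\{\,\|g(t)\| : \rho(t,\one)\le\gamma\,\},
\]
where $C$ depends only on $k$, $\nu$, and $\gamma$.
\end{lemma}

\section{A Lower Bound for All Algorithms}

We call $x_i$ and $x_i\pm x_j$ ($i<j$) the \emph{basic forms}, and we define the
\emph{gap distance}
\[
  d(x,x')=\max\{\,\rho(\ell(x),\ell(x')) : \ell \text{ is a basic form}\,\}.
\]
The signs of the basic forms partition $\R^n$ into finitely many \emph{cells}, and
$d(x,x')$ is finite exactly when $x$ and $x'$ lie in the same cell.
An algorithm can identify the cell of its input by comparisons.
Orthants and sets such as $0\le x_1<\dots<x_n$ are unions of cells.

Let $0=s_0<s_1<\dots<s_k$ be the distinct members of $\{0,|x_1|,\dots,|x_n|\}$.
The gaps $y_j=s_j-s_{j-1}$ are linear coordinates that identify the cell of $x$
with $(0,\infty)^k$.
On the cell, each gap is a basic form up to sign, so it can be computed with at
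most one rounding error. Conversely, each basic form is, up to sign, a nonnegative
integer combination of the gaps. Therefore
\begin{equation}\label{d-gaps}
  d(x,x')=\rho(y,y')
\end{equation}
for points of the same cell.
We measure the sensitivity of $f\colon D\to\R^m$ to the gaps by
\[
  \omega(x,\gamma)=\sup\{\,\rho(f(x'),f(x)) : x'\in D,\ d(x,x')\le\gamma\,\}.
\]

The next result shows that rounding errors can make any algorithm confuse two
inputs with nearly the same gaps. The errors needed do not grow with the length of
the computation.

\begin{lemma}\label{lem.transport}
Let $d(x,x')\le\gamma$. For every $u$-run of an algorithm on $x'$ there is a
$(u+3\gamma)$-run on $x$ that follows the same path, and in which each stored
number is within $\rho$-distance $\gamma$ of its counterpart.
\end{lemma}

\begin{proof}
Let $\phi\colon\R\to\R$ be the odd, continuous function that maps each interval
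$[s'_{j-1},s'_j]$ linearly and increasingly onto $[s_{j-1},s_j]$ and has slope $1$
beyond $s'_k$.
Then $\phi(x'_i)=x_i$ for all $i$, and by \eqref{d-gaps} all the slopes of $\phi$
lie in $[\eu^{-\gamma},\eu^{\gamma}]$.
Since $\phi(a)+\phi(b)=\phi(a)-\phi(-b)$, we have, for all real $a$ and $b$,
\begin{equation}\label{phi}
  \rho(\phi(a),a)\le\gamma,\qquad
  \rho\bigl(\phi(a)\pm\phi(b),\,a\pm b\bigr)\le\gamma .
\end{equation}

Replace every number $v$ in the run on $x'$ by $\phi(v)$.
Negations and comparisons are preserved because $\phi$ is odd and strictly
increasing.
Suppose that an operation had exact result $w$ and computed result $v$, and let
$\widetilde w$ be its exact result for the new operands.
By \eqref{phi}, $\rho(w,\widetilde w)$ is at most $2\gamma$ for a product or
quotient and at most $\gamma$ for the other operations. Hence
\[
  \rho(\phi(v),\widetilde w)\le\rho(\phi(v),v)+\rho(v,w)+\rho(w,\widetilde w)
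  \le u+3\gamma,
\]
so the new numbers form a $(u+3\gamma)$-run on $x$.
\end{proof}

\begin{theorem}\label{thm.lower}
For any $f\colon D\to\R^m$, any algorithm, and any $x,x'\in D$ with
$d(x,x')\le u/3$,
\begin{equation}\label{lower0}
  \rho(f(x),f(x'))\le\err(x,u)+\err(x',0)+d(x,x').
\end{equation}
In particular, if the algorithm computes $f$ on $D$ in exact arithmetic then
\begin{equation}\label{lower}
  \err(x,u)\ge\omega(x,u/3)-u/3 .
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $\err(x',0)$ is finite. Let $v$ be the output of the exact run
on $x'$. By Lemma~\ref{lem.transport}, some $u$-run on $x$ has an output within
$d(x,x')$ of $v$. The triangle inequality gives \eqref{lower0}, and taking the
supremum over $x'$ gives \eqref{lower}.
\end{proof}

For example, on the cell $0<x_1<x_2<-x_3$ we have $x_1+x_2+x_3=y_1-y_3$.
Hence $\omega(x,\gamma)=\infty$ at $x=(1,2,-3)$ for all $\gamma>0$, and we recover
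the result of \cite{ddh06} that three numbers cannot be added accurately, now with
division, roots, and iteration allowed.

Note that the run used in the proof of Theorem~\ref{thm.lower} adds by the rule
$a\oplus b=\phi(\phi^{-1}(a)+\phi^{-1}(b))$, and multiplies similarly.
These operations make $\R$ an ordered field.
So the bound would survive even if we added to the model the assumptions that
rounded arithmetic is deterministic, monotonic, associative, and distributive.

\section{Stable and Optimal Algorithms}

We now show that \eqref{lower} is attainable.
The idea can be seen in the evaluation of $s^2-t^3$ near $y=\one$, where
$s=y_1-y_3^2$ and $t=y_2-y_3^2$.
The computed $\wh s$ and $\wh t$ may have no correct digits.
But $(s,t,y_3)$ is a coordinate system, so they are the exact values of $s$ and
$t$ at a nearby point, and from then on they can be regarded as exact data.
The errors in forming $\wh s^{\,2}$ and $\wh t^{\,3}$ merely move that point a
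little further.
Resolution of singularities supplies a sequence of such changes of coordinates for
any polynomials.

\begin{theorem}\label{thm.stable}
For every polynomial map $p\colon\R^n\to\R^m$ there are a finite algorithm, which
takes no roots, and constants $c,u_0>0$ with the following property.
For all $x\in\R^n$ and $0\le u\le u_0$, the output $\wh p$ of every $u$-run on $x$
satisfies
\begin{equation}\label{stable}
  \rho(\wh p,p(x'))\le cu \quad\text{for some $x'$ with}\quad d(x,x')\le cu .
\end{equation}
\end{theorem}

Since $\rho(x,x')\le d(x,x')$, the backward error is small componentwise.
The same $x'$ serves for all $m$ components, so the computed signs are exactly
those of $p(x')$.
Applied to the determinant and the adjugate, for example, the theorem gives for
each order a method that, for some $\Delta A$ with $|\Delta A|\le O(u)|A|$, either
finds $A+\Delta A$ to be singular or returns every entry of $(A+\Delta A)^{-1}$
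with relative error $O(u)$.

\subsection{Resolution of Singularities}

Let $P=(P_1,\dots,P_m)$ be nonzero real polynomials in $y_1,\dots,y_k$.
Let $X_0$ be affine $k$-space over $\R$ and let $E_0=\{y_1\cdots y_k=0\}$.
By \emph{local coordinates} at a real point of a smooth variety we mean a regular
system of parameters of its local ring, and by a \emph{unit} a function that is
regular and nonzero at the point.
We use Hironaka's theorem \cite[Main Theorem~II]{hiro64} in the following form,
which is the resolution of the marked ideal $(X_0,(P_1\cdots P_m),E_0,1)$ in the
terminology of \cite[sec.~2]{wlod05}.

\begin{theorem}\label{thm.hironaka}
There are smooth varieties $X_1,\dots,X_r$ over $\R$, where
$\pi_i\colon X_{i+1}\to X_i$ is the blow-up of a smooth center
$Z_i\subsetneq X_i$ and $E_{i+1}=\pi_i^{-1}(E_i\cup Z_i)$, such that the following
hold at every real point $a$ of $X_i$.
\begin{enumerate}
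\item
There are local coordinates $t_1,\dots,t_k$ and a Zariski neighborhood of $a$ in
which $E_i=\{\prod_{j\in J}t_j=0\}$ and, if $a\in Z_i$, the ideal of $Z_i$ is
generated by the $t_j$ with $j\in I$, for some index sets $I$ and $J$.
\item
If $i=r$ then the pullback of each component of $P$ is a unit times a monomial in
the $t_j$ with $j\in J$.
\end{enumerate}
\end{theorem}

We write $P$ also for the pullback of $P$ to $X_i$.
We embed an affine neighborhood of $a$ in an affine space, so that real points
near $a$ are vectors, and $\|\cdot\|$ denotes the $\infty$-norm.
The next lemma says that $P$ can be evaluated stably if we know the point with a
small absolute error and the equations of $E_i$ with small relative errors.

\begin{lemma}\label{lem.local}
For every real point $a$ of $X_i$ there are a neighborhood $V$ of $a$ in
$X_i(\R)$ and a finite algorithm without roots with the following property for all
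sufficiently small $u\ge0$.
If $\xi\in V$ and the algorithm is given $\wh\xi$ and $\wh t_j$ $(j\in J)$ with
\begin{equation}\label{local-in}
  \|\wh\xi-\xi\|\le u,\qquad \rho(\wh t_j,t_j(\xi))\le u\quad(j\in J),
\end{equation}
then every $u$-run returns $\wh P$ such that, for some $\xi'\in X_i(\R)$,
\begin{equation}\label{local-out}
  \rho(\wh P,P(\xi'))=O(u),\qquad \|\xi'-\xi\|=O(u),\qquad
  \rho(t_j(\xi'),t_j(\xi))=O(u)\quad(j\in J).
\end{equation}
\end{lemma}

\begin{proof}
A function regular at $a$ is a quotient of polynomials whose denominator is nonzero
at $a$. Near $a$ it is therefore Lipschitz and can be evaluated from $\wh\xi$ with
absolute error $O(u)$. For a unit these statements also hold in the relative sense.
Two embeddings are related by regular functions, and the $t_j$ with $j\in J$ are
unique up to order and multiplication by units, so the assertion does not depend
on these choices.
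Errors $O(u)$ can be allowed in \eqref{local-in}, since we can replace $u$ by a
multiple of $u$.

We use descending induction on $i$.
For $i=r$ we evaluate the units from $\wh\xi$ and the monomials from the
$\wh t_j$, and take $\xi'=\xi$.
Let $i<r$. If $a\notin Z_i$ then $\pi_i$ is an isomorphism over a neighborhood of
$a$ that matches $E_{i+1}$ with $E_i$, and the assertion is inherited.
So suppose that $a\in Z_i$.
Let $U$ be an affine neighborhood of $a$ on which
Theorem~\ref{thm.hironaka}(a) holds and the differentials of the $t_j$ are
independent.

\emph{Making the coordinates exact.}
For $j\notin J$ compute $\wh t_j$ by evaluating $t_j$ at $\wh\xi$.
Then $\|\wh t-t(\xi)\|=O(u)$.
The map $t$ is a diffeomorphism from a neighborhood of $a$ in $U(\R)$ onto a
neighborhood of $0$ in $\R^k$. So for small $V$ and $u$ there is a real point
$\xi_1$ with
\begin{equation}\label{xi1}
  t(\xi_1)=\wh t,\qquad \|\xi_1-\xi\|=O(u),\qquad
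  \rho(t_j(\xi_1),t_j(\xi))\le u\quad(j\in J).
\end{equation}

\emph{Lifting the point.}
Find $j_0\in I$ for which $|\wh t_{j_0}|$ is largest, and put
$I'=I\setminus\{j_0\}$ and $J'=J\cup\{j_0\}$.
The corresponding chart of the blow-up is
\[
  W=\{\,(\xi,s) : \xi\in U,\ t_j(\xi)=s_j\,t_{j_0}(\xi)\text{ for } j\in I'\,\},
  \qquad \pi_i(\xi,s)=\xi .
\]
On $W$ let $\tau_j=s_j$ for $j\in I'$ and $\tau_j=t_j$ otherwise.
These functions have independent differentials, and
$E_{i+1}\cap W=\{\prod_{j\in J'}\tau_j=0\}$.
Let $\zeta=(\xi_1,s)$, where $s_j=\wh t_j/\wh t_{j_0}$, or $s=0$ if
$\wh t_{j_0}=0$. Then $\zeta\in W(\R)$ and $\|s\|\le1$.
After carrying out the divisions we know $\zeta$ with absolute error $O(u)$ and,
by \eqref{xi1}, every $\tau_j(\zeta)$ to within $\rho$-distance $u$.

\emph{Choosing a neighborhood.}
The set $K=\{(a,s):\|s\|\le1\}\subseteq W(\R)$ is compact.
For each $b\in K$ the induction hypothesis gives a neighborhood $V_b$ and an
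algorithm, for which the equations of $E_{i+1}$ are the $\tau_j$ with $j\in J'$
and $\tau_j(b)=0$.
Shrink $V_b$ so that it is bounded and the other $\tau_j$ with $j\in J'$ are
bounded away from zero on it, and choose $\epsilon_b>0$ so that $V_b$ contains all
points of $W(\R)$ within $3\epsilon_b$ of $b$.
Finitely many of the open balls with center $b$ and radius $\epsilon_b$ cover $K$,
and for small $V$ and $u$ one of them contains $\zeta$.
Among their centers, select a $b$ whose computed distance from $\zeta$ is less
than $2\epsilon_b$. For small $u$ such a $b$ exists, and any such $b$ has
$\zeta\in V_b$.

\emph{Returning to $X_i$.}
The algorithm for $b$ gives $\wh P$ with $\rho(\wh P,P(\zeta'))=O(u)$, where
$\zeta'\in W(\R)$ and $\|\zeta'-\zeta\|=O(u)$.
Moreover $\rho(\tau_j(\zeta'),\tau_j(\zeta))=O(u)$ for all $j\in J'$: by
\eqref{local-out} if $\tau_j(b)=0$, and otherwise because $\tau_j$ is Lipschitz
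and bounded away from zero.
Put $\xi'=\pi_i(\zeta')$.
For $j\in J$ the pullback of $t_j$ is $\tau_j$ or $\tau_j\tau_{j_0}$, so
$\rho(t_j(\xi'),t_j(\xi_1))=O(u)$.
With \eqref{xi1} this gives \eqref{local-out}.
Only finitely many $j_0$ and $b$ occur, so the algorithm is finite and the
constants are uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.stable}]
Identify the cell of $x$ and compute its gaps $y$.
On the cell, $p(x)=P(y)$ for a polynomial map $P$. We return zero for components
that vanish identically, and discard them.
By \eqref{d-gaps} it suffices to compute, from an approximation $\wh y$ with
$\rho(\wh y,y)=O(u)$, a vector $\wh P$ with $\rho(\wh P,P(y'))=O(u)$ and
$\rho(y',y)=O(u)$.

If $\wh y_j$ exceeds the computed constant $1$, write $P$ as a power of $y_j$ times
a polynomial map in $1/y_j$ and the other variables.
The power and the reciprocal are computed with relative error $O(u)$, and they
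change by a relative amount $O(u)$ when $y$ is replaced by $y'$.
We may therefore assume that $y\in(0,2]^k$.
Now apply Lemma~\ref{lem.local} with $i=0$ at each point $b$ of the compact set
$[0,2]^k$, and select among finitely many neighborhoods as in its proof.
We have $\rho(y'_j,y_j)=O(u)$ by \eqref{local-out} if $b_j=0$, and because $y_j$ is
bounded away from zero otherwise.
\end{proof}

\subsection{An Algorithm That Is Optimal at Every Input}

\begin{theorem}\label{thm.optimal}
Let $f=p/q$, where $p\colon\R^n\to\R^m$ and $q\colon\R^n\to\R$ are polynomial, and
let $D=\{x:q(x)\ne0\}$.
There are constants $c,u_0>0$ and a finite algorithm without roots, which computes
$f$ in exact arithmetic, whose error $\err_*$ satisfies
\begin{equation}\label{twosided}
  \omega(x,u/3)-u/3\le\err_*(x,u)\le\omega(x,cu)+cu
\end{equation}
for all $x\in D$ and $0<u\le u_0$.
Consequently, if $\err$ is the error of any other algorithm that computes $f$ on
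$D$ in exact arithmetic then, for the same $x$ and $u$,
\begin{equation}\label{optimal}
  \err_*(x,u)\le\err(x,3cu)+2cu .
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{lower}, only the upper bound in \eqref{twosided} needs proof, and we can
treat each component separately.
It would follow at once from Theorem~\ref{thm.stable} were it not that $q(x')$
may vanish.
On a cell that meets $D$, regard $p$ and $q$ as polynomials in the gaps, and choose
a vector $v$ at which the homogeneous part of $q$ of highest degree is nonzero.
Write
\[
  p(y+\epsilon v)=\sum_j p_j(y)\epsilon^j,\qquad
  q(y+\epsilon v)=\sum_j q_j(y)\epsilon^j .
\]
One of the $q_j$ is a nonzero constant.
Apply Theorem~\ref{thm.stable}, with constant $c_1$, to all the $p_j$ and $q_j$
together, and return $\wh p_j/\wh q_j$ for the first $j$ with $\wh q_j\ne0$.
For $u=0$ this is $f(x)$.

Let $u>0$ and let $y'$ be the gaps of the point $x'$ in \eqref{stable}.
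Then $j$ is the first index with $q_j(y')\ne0$.
We may assume that $w=\omega(x,(c_1+1)u)$ is finite.
For small $\epsilon>0$ the point with gaps $y'+\epsilon v$ lies in $D$ and within
gap distance $(c_1+1)u$ of $x$, so the value of $f$ there lies in the compact set
$\{z:\rho(z,f(x))\le w\}$.
Being bounded as $\epsilon\to0$, this value tends to $p_j(y')/q_j(y')$, which
therefore lies in the same set. Hence $\err_*(x,u)\le w+2c_1u$.
\end{proof}

The constant in \eqref{optimal} depends only on $p$ and $q$.
Thus, given a fixed number of extra digits, one finite algorithm matches every
competitor at every input to within $O(u)$, including competitors designed for
that input.

\section{Accurate Evaluation of Polynomials}

We turn to the setting of Demmel, Dumitriu, and Holtz \cite{ddh06}.
A \emph{classical} algorithm is a finite one that uses no divisions, roots, or
constants. It is \emph{accurate} on $D$ if $\sup_{x\in D}\err(x,u)\to0$ as
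$u\to0$.
A polynomial with such an algorithm on $\R^n$ must have integer coefficients and
zero constant term.

\subsection{Algorithms With Branching}

On each cell we expand a polynomial $p$ in the gaps and write
\[
  p=\sum_\alpha c_\alpha y^\alpha,\qquad p^\sharp=\sum_\alpha|c_\alpha|y^\alpha .
\]

\begin{theorem}\label{thm.poly}
Let $p\in\Z[x_1,\dots,x_n]$ with $p(0)=0$ and let $D$ be $\R^n$ or any other union
of cells. The following are equivalent.
\begin{enumerate}
\item Some algorithm has $\sup_{x\in D}\err(x,u)<\infty$ for some $u>0$.
\item There is a constant $K$ such that $p^\sharp\le K|p|$ on every cell in $D$.
\item There is an accurate classical algorithm for $p$ on $D$.
\item On every cell in $D$, either $p$ or $-p$ is a quotient of two polynomials in
the gaps with nonnegative coefficients.
\end{enumerate}
Whether these conditions hold is decidable.
\end{theorem}

\begin{proof}
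(a)$\Rightarrow$(b):
By \eqref{lower0}, $\omega(x,u/3)$ is bounded on $D$, say by $w$.
Lemma~\ref{lem.coeff} with $g(t)=p(t_1y_1,\dots,t_ky_k)$ and $\gamma=u/3$ gives
$p^\sharp\le C\eu^{w}|p|$.

(b)$\Rightarrow$(c):
Identify the cell, compute the gaps, and sum the terms $c_\alpha y^\alpha$, forming
integer multiples by repeated addition and zero as $x_1-x_1$.
Each term acquires at most $N$ factors $\eu^\delta$, for some fixed $N$, so
\[
  |\wh p-p|\le(\eu^{Nu}-1)p^\sharp\le K(\eu^{Nu}-1)|p| .
\]

(b)$\Rightarrow$(d):
If $p$ is not identically zero on the cell then it has no zero there, so we may
assume that $p\ge p^\sharp/K$.
Let $F$ be the face of the Newton polytope of $p$ on which $v^T\alpha$ is maximal,
and let $p_F=\sum_{\alpha\in F}c_\alpha y^\alpha$.
Replacing $y_j$ by $\lambda^{v_j}y_j$ and letting $\lambda\to\infty$ gives
$p_F\ge p_F^\sharp/K>0$ for $y>0$.
Now we use an extension of P\'olya's theorem \cite[Thm.~1 and Prop.~2.7]{bstw25},
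of a kind going back to Handelman \cite{hand85}: if $p_F>0$ on $(0,\infty)^k$ for
every nonempty face $F$, including the polytope itself, then
$(\sum_{c_\alpha\ne0}y^\alpha)^M p$ has nonnegative coefficients for some $M$.

Clearly (c) implies (a). So does (d), since the quotient can be evaluated from the
gaps without subtraction.
Finally, (b) is a first-order sentence about the real numbers, so Tarski's
procedure decides it.
\end{proof}

The theorem says that there is just one algorithm to try: sort, take differences,
and expand. If it is not accurate then no algorithm can guarantee even the order of
magnitude of $p$.
Part (d) shows that, although an accurate algorithm need not satisfy NIC, every
polynomial that can be evaluated accurately on $D$ has an algorithm that does.
For real coefficients the same proof shows that (a), (b), and (d) are equivalent.

\subsection{Algorithms Without Branching}

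\begin{theorem}\label{thm.nobranch}
Let $D\subseteq\R^n$ have nonempty interior.
A polynomial $p$ has an accurate classical algorithm on $D$ that makes no
comparisons if and only if it is an integer linear combination of nonempty products
$w$ of at most $\deg p$ basic forms, each satisfying $|w|\le K|p|$ on $D$ for some
constant $K$.
\end{theorem}

\begin{proof}
Given such a representation, evaluating it term by term is accurate.

For the converse, let $\epsilon_i=\eu^{\delta_i}$ be the factor introduced by the
$i$th operation. Each stored number is a polynomial $v(x,\epsilon)$.
Let $\|v\|_x$ be the sum of the moduli of its coefficients as a polynomial in
$\epsilon$.
We claim that $v(x,\one)$ is an integer combination of nonempty products $w$ of
basic forms with $|w(x)|\le C\|v\|_x$ for all $x$.

The claim holds for the inputs and is preserved by negation.
It is preserved by multiplication because
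$\|a\|_x\|b\|_x\le C\|ab\|_x$ for polynomials of bounded degree, by compactness of
the unit sphere.
Consider a sum $v=\epsilon_i(a+b)$.
If $a$ and $b$ are inputs up to sign then $a+b$ is an integer multiple of a basic
form. If they are the same stored number up to sign then $a+b$ is $0$ or $2a$.
Otherwise one of them, say $b$, is up to sign the result of an operation $j$
performed after $\pm a$ became available.
Then $\epsilon_j$ divides $b$ and does not occur in $a$, so
$\|v\|_x=\|a\|_x+\|b\|_x$. The claim follows in each case.

If the algorithm is accurate then its output satisfies $\|\wh p\|_x\le C|p(x)|$ on
$D$, by Lemma~\ref{lem.coeff}. Also $\wh p(x,\one)=p(x)$ on $D$, and hence
identically. The products are homogeneous, so those of degree greater than
$\deg p$ sum to zero and can be dropped.
\end{proof}

For a semialgebraic $D$ defined over the rationals this condition is decidable:
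we test each of the finitely many products by Tarski's procedure and then solve a
linear system over the integers.

It is conjectured in \cite[sec.~2.4]{ddh06} that branching enlarges the class of
polynomials that can be evaluated accurately.
We prove this with Robinson's polynomial (see \cite{rezn00}),
\[
  R=a(a-b)(a-c)+b(b-a)(b-c)+c(c-a)(c-b),\qquad (a,b,c)=(x_1^2,x_2^2,x_3^2).
\]

\begin{corollary}\label{cor.robinson}
The polynomial $R$ has an accurate classical algorithm on $\R^3$, but it has none
without comparisons.
\end{corollary}

\begin{proof}
By symmetry it suffices to consider cells on which $a\ge b\ge c$. There the identity
\[
  R=(a-b)^2\bigl(a+(b-c)\bigr)+c(a-c)(b-c)
\]
shows that $R$ has nonnegative coefficients in the gaps, because
$a-b=(|x_1|-|x_2|)(|x_1|+|x_2|)$, and similarly for $a-c$ and $b-c$.
Hence $R\ge0$, and Theorem~\ref{thm.poly}(b) holds with $K=1$.

Now $R$ vanishes at the ten points
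\[
  (1,\pm1,\pm1),\quad(1,\pm1,0),\quad(1,0,\pm1),\quad(0,1,\pm1),
\]
and since it is nonnegative it vanishes to at least second order at each.
A product $w$ of basic forms with $|w|\le KR$ must therefore have two factors
vanishing at each point, which makes $20$ incidences.
But a basic form vanishes at no more than three of the points, so six factors give
at most $18$. No product satisfies the conditions of Theorem~\ref{thm.nobranch}.
\end{proof}

\section{General Domains and Black-Box Operations}

We now let $f\colon D\to\R^m$ be any semialgebraic function on any semialgebraic
domain. This class includes the singular values and the real and imaginary parts of
the suitably ordered eigenvalues of a matrix with rational function entries.
We first extend Theorem~\ref{thm.stable} to such functions, at the price of fixing
a tolerance.

\begin{lemma}\label{lem.semialg}
Let $F\colon\R^s\to\R^m$ be semialgebraic and let $\theta>0$.
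There are a finite algorithm and a $u>0$ such that every $u$-run on any
$z\in\R^s$ returns $\wh F$ with $\rho(\wh F,F(z'))\le\theta$ for some $z'$ with
$\rho(z,z')\le\theta$.
\end{lemma}

\begin{proof}
The graph of a component $G$ of $F$ is defined by sign conditions on finitely many
polynomials $\sum_{i=0}^{\nu}a_i(z)w^i$.
For each $z$, one of these is a nonzero polynomial in $w$ that vanishes at $G(z)$,
since otherwise the conditions would hold for all $w$ near $G(z)$.
If $G(z)\ne0$ then its two terms of largest modulus, $a_iG^i$ and $a_jG^j$ with
$i<j$, are nonzero and agree in modulus to within a factor $\nu$. Thus
\[
  \nu^{-1}\le\frac{|G(z)|}{|a_i(z)/a_j(z)|^{1/(j-i)}}\le\nu .
\]
By cutting $[\nu^{-1},\nu]$ into short intervals we can partition $\R^s$ into
finitely many semialgebraic sets, on each of which every component of $F$ is either
zero or within $\rho$-distance $\theta/2$ of a fixed expression
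$c|a_i/a_j|^{1/(j-i)}$ with $a_ia_j\ne0$.
Apply Theorem~\ref{thm.stable} to all the $a_i$ together with the polynomials that
define these sets. The computed signs identify the set containing $z'$, and we
evaluate its expressions at $z'$ with relative error $O(u)$.
\end{proof}

Following \cite{ddh06}, we enlarge the model by a \emph{library}: a finite set $Q$
of real polynomials, each available as a single operation with one rounding error.
Examples are the fused multiply--add, inner products of a fixed length, and
determinants of a fixed order.
We include $a+b$ and $ab$ in $Q$, and let $r$ be the largest number of arguments
and $\nu$ the largest degree.
An exactly known constant can be treated as an extra input that is constant on $D$.

A library can reveal information only partially. From
$1+t(x_1+x_2+x_3)$ we learn the sum only if $t$ is large enough, and a finite
algorithm has a limited range of magnitudes at its disposal.
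The next definitions take account of this.

Let $H$ be the finite set of polynomials $h(x,t)$, $t\in\R^r$, obtained from members
of $Q$ by replacing each argument by $0$, some $\pm x_i$, or some $\pm t_j$.
Write $h_x=h(x,\cdot)$. For $g=\sum_\alpha g_\alpha t^\alpha$ and $t>0$ put
$\|g\|_t=\sum_\alpha|g_\alpha|t^\alpha$.
Let $\mu(x)$ be the largest of $2$ and the numbers $\|h_x\|_{\one}^{\pm1}$ with
$h\in H$ and $h_x\ne0$.
We say that $x'$ is \emph{$(\gamma,T)$-close} to $x$ if
\[
  \|h_{x'}-h_x\|_t\le\gamma\|h_x\|_t
  \quad\text{for all } h\in H \text{ and } t\in[1/T,T]^r .
\]

\begin{theorem}\label{thm.library}
For a semialgebraic function $f\colon D\to\R^m$ and a library $Q$ the following are
equivalent.
\begin{enumerate}
\item
For every $\eta>0$ there are a finite algorithm using $Q$ and a $u>0$ such that
$\err(x,u)\le\eta$ for all $x\in D$.
\item
For every $\eta>0$ there is a $\gamma\in(0,1)$ such that for every $M\ge2$ there is
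a $T\ge1$ for which $\rho(f(x),f(x'))\le\eta$ whenever $x,x'\in D$, $\mu(x)\le M$,
and $x'$ is $(\gamma,T)$-close to $x$.
\end{enumerate}
If $f$, $D$, and $Q$ are defined over the rationals then it is decidable whether
these conditions hold.
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b):
Take an algorithm with $\err(x,u)\le\eta/3$ on $D$ that performs at most $N$
operations, with results $v_1,\dots,v_N$; unused $v_j$ are set to zero.
Let $H^+$ be defined like $H$, with $v_1,\dots,v_N$ in place of $t_1,\dots,t_r$.
We claim that there is a $\kappa>0$ such that for every $x\in D$ some $(u/2)$-run
satisfies
\begin{equation}\label{nocancel}
  |h(x,v)|\ge\kappa\sum_\alpha|h_\alpha(x)|\,|v^\alpha|
  \quad\text{for all } h=\sum_\alpha h_\alpha(x)v^\alpha\in H^+ .
\end{equation}

Let $H_k$ be the set of coefficients of members of $H^+$ regarded as polynomials in
$v_{k+1},\dots,v_N$. Each $g\in H_k$ has the form $\sum_jg_jv_k^j$ with
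$g_j\in H_{k-1}$.
Suppose that $v_1,\dots,v_{k-1}$ have been chosen and that the $k$th operation has
exact result $w$. We choose $v_k=w\eu^\delta$, $|\delta|\le u/2$, so that
\begin{equation}\label{onestep}
  |g|\ge\kappa_1\sum_j|g_j|\,|v_k|^j\quad\text{for all } g\in H_k .
\end{equation}
This is possible with $\kappa_1\in(0,1]$ independent of $x$.
Indeed, for a fixed number of nonzero vectors $c^{(l)}\in\R^{\nu+1}$ the quantity
\[
  \max_{|\delta|\le u/2}\,\min_l\,
  \frac{|\sum_jc^{(l)}_j\eu^{j\delta}|}{\sum_j|c^{(l)}_j|\eu^{j\delta}}
\]
is positive, continuous, and invariant under scaling of each vector, so it has a
positive minimum. We apply this to those vectors $(g_jw^j)_j$ that are nonzero.
Iterating \eqref{onestep} gives \eqref{nocancel} with $\kappa=\kappa_1^N$.

Fix this run. If we put zero for the $v_j$ that vanish and rename the others, the
sum in \eqref{nocancel} becomes $\|h_x\|_t$ for some $h\in H$, where each $t_i$ is
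$1$ or a nonzero $|v_j|$.
Let $\mu(x)\le M$. The nonzero inputs have moduli in $[1/M,M]$, since $x_i\in H$.
If the earlier nonzero results have moduli in $[1/S,S]$ then, by \eqref{nocancel},
a nonzero exact result of a library operation has modulus between
$\kappa/(MS^{\nu})$ and $MS^{\nu}$.
Quotients, roots, and the finitely many constants are also bounded above and below.
By induction, all nonzero $|v_j|$ lie in $[1/T,T]$, where $T$ depends on $M$ but
not on $x$.

If $x'\in D$ is $(\gamma,T)$-close to $x$ then \eqref{nocancel} gives
\[
  |h(x',v)-h(x,v)|\le(\gamma/\kappa)\,|h(x,v)|\quad\text{for all } h\in H^+ .
\]
This covers the inputs, the library operations, and the differences whose signs
decide the comparisons. Quotients and roots change by a relative amount
$O(\gamma)$.
So for $\gamma$ small enough, independently of $M$, the same numbers
$v_1,\dots,v_N$ form a $u$-run on $x'$, and $\rho(x,x')\le\eta/3$.
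The outputs of the two runs are within $\eta/3$ of each other, and hence
$\rho(f(x),f(x'))\le\eta$.

(b)$\Rightarrow$(a):
Fix $\eta$ and the corresponding $\gamma$.
The infimum of the admissible $T$ is a nondecreasing semialgebraic function of
$M\ge2$, so it is less than $M^N$ for some integer $N$. Thus, for $x,x'\in D$,
\begin{equation}\label{polyT}
  \rho(f(x),f(x'))\le\eta\quad\text{if $x'$ is $(\gamma,\mu(x)^N)$-close to $x$.}
\end{equation}
The algorithm will approximate all the polynomials $h_x$ and then return the value
of $f$ at a point consistent with them.

\emph{Probing.}
Let $h\in H$ and $h_x=\sum_\alpha g_\alpha t^\alpha$.
Given a stored vector $t>0$, evaluate $h(x,j_1t_1,\dots,j_rt_r)$ for all
$j_i\in\{1,\dots,\nu+1\}$.
Once its arguments have been formed each value takes one library operation, so it
has error $O(u)\|h_x\|_t$. Interpolation then gives numbers $\wh g_\alpha$ with
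\begin{equation}\label{probe}
  |\wh g_\alpha-g_\alpha|\,t^\alpha=O(u)\|h_x\|_t .
\end{equation}
We call this a probe at $t$.
If $h_x\ne0$, the exponent $\beta$ with the largest computed
$|\wh g_\beta|t^\beta$ satisfies $\|h_x\|_t\le C|g_\beta|t^\beta$, so $g_\beta$ is
found to within a factor $2$ when $u$ is small. We say that the probe reveals
$\beta$.
Probes at the computed vector $\one$ show which $h_x$ are zero and give $\mu(x)$ to
within a factor $2$. From this we compute a number $T\ge4\mu(x)^N$.

\emph{Approximating $h_x$ on a box.}
Fix $h$ with $h_x\ne0$ and an exponent $\alpha$ of degree at most $\nu$.
Let $B$ be the set of exponents revealed so far and put
\[
  \psi(t)=\max_{\beta\in B}|g_\beta|\,t^{\beta-\alpha}\le\|h_x\|_t\,t^{-\alpha}.
\]
A minimizer of $\psi$ on $[1/T,T]^r$ can be chosen as a semialgebraic function of
$T$ and the $|g_\beta|$.
Changing $T$, the $|g_\beta|$, or $t$ by bounded factors changes $\psi(t)$ and the
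minimum by bounded factors. So Lemma~\ref{lem.semialg} lets us compute $t>0$ with
$\psi(t)\le C\min\psi$.
Probe at $t$. If a new exponent is revealed, add it to $B$ and repeat; this can
happen only a bounded number of times. Otherwise
\[
  \|h_x\|_t\,t^{-\alpha}\le C\psi(t)\le C^2\|h_x\|_s\,s^{-\alpha}
  \quad\text{for all } s\in[1/T,T]^r,
\]
and we keep the $\wh g_\alpha$ from this probe.
By \eqref{probe}, doing so for every $\alpha$ yields a polynomial $\wh h$ with
\begin{equation}\label{hhat}
  \|\wh h-h_x\|_s=O(u)\|h_x\|_s\quad\text{for all } s\in[1/T,T]^r .
\end{equation}
If $h_x=0$ we take $\wh h=0$.

\emph{Choosing a consistent point.}
Let $z$ consist of $T$ and the coefficients of all the $\wh h$.
Say that $x'\in D$ fits $z$ if
$\|\wh h-h_{x'}\|_s\le(\gamma/3)\|\wh h\|_s$ for all $h\in H$ and
$s\in[2/T,T/2]^r$.
Let $F(z)$ be the value of $f$ at a semialgebraically chosen point that fits $z$,
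or zero if there is none.
Apply Lemma~\ref{lem.semialg} to $F$, with $\theta\le\min(\eta,\log2)$.
The output is within $\theta$ of $F(z')$, where $z'$ consists of some $T'$ and
$\wh h'$ and $\rho(z,z')\le\theta$. We have
\[
  [\mu(x)^{-N},\mu(x)^N]\subseteq[2/T',T'/2]\subseteq[1/T,T].
\]
If $\theta$ and $u$ are small enough then $x$ fits $z'$, by \eqref{hhat}.
Hence $F(z')=f(x')$ for some $x'$ that also fits $z'$, and for
$s\in[2/T',T'/2]^r$,
\[
  \|h_{x'}-h_x\|_s\le\frac{2\gamma}{3}\|\wh h'\|_s
  \le\frac{2\gamma/3}{1-\gamma/3}\|h_x\|_s\le\gamma\|h_x\|_s .
\]
By \eqref{polyT} the error is at most $2\eta$, which proves (a).

Finally, the relation $\rho(a,b)\le\eta$ is semialgebraic in $a$, $b$, and
$\eu^\eta$, so (b) is a first-order sentence and is decidable.
\end{proof}

When the conditions hold, an algorithm for a given rational $\eu^\eta$ can also be
found. Rational constants suffice, since a small change in a constant can be
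absorbed in its rounding error. So we can enumerate finite algorithms and rational
values of $\eu^u$, and test each pair by Tarski's procedure.

Theorem~\ref{thm.library} departs from the conventions of \cite{ddh06} in two ways:
it allows division, roots, and constants, and it lets the algorithm depend on
$\eta$. Under their stricter conventions we have not settled the case of black
boxes, or that of branching algorithms on domains that are not unions of cells.

Without black boxes the criterion takes a simple form.

\begin{corollary}\label{cor.uc}
A semialgebraic function $f$ is accurately computable on $D$ if and only if
$\sup_{x\in D}\omega(x,\gamma)\to0$ as $\gamma\to0$. In this case finite algorithms
suffice.
\end{corollary}

\begin{proof}
Necessity follows from \eqref{lower0}.
For sufficiency take $Q=\{a+b,ab\}$. The basic forms belong to $H$, so if $x'$ is
$(\gamma,1)$-close to $x$ and $\gamma\le1/2$ then $d(x,x')\le2\gamma$.
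Hence Theorem~\ref{thm.library}(b) holds with $T=1$.
\end{proof}

\section{Singular Values}

We return to the model without black boxes.
Let $\sigma(A)=(\sigma_1,\dots,\sigma_m)$ be the singular values of
$A\in\R^{m\times m}$ in nonincreasing order, and let $C_j(A)$ be the $j$th compound
matrix, whose entries are the minors of order $j$. Recall that
\begin{equation}\label{compound}
  \|C_j(A)\|_2=\sigma_1\sigma_2\cdots\sigma_j .
\end{equation}

\subsection{Parametrized Matrices}

For accurate singular values it is necessary to be able to compute $|\det A|$
accurately, and it is sufficient to be able to compute all the minors accurately
\cite{dges99}. The exact condition lies between these two.

\begin{theorem}\label{thm.svd}
Let the entries of $A(x)\in\R^{m\times m}$ be polynomials in $x$ and let $D$ be a
union of cells. On each cell write $C_j(A)=\sum_\alpha M_{j\alpha}y^\alpha$.
The following are equivalent.
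\begin{enumerate}
\item Some algorithm for $\sigma(A(x))$ has $\sup_{x\in D}\err(x,u)<\infty$ for
some $u>0$.
\item There is a constant $K$ such that
$\sum_\alpha\|M_{j\alpha}\|_2\,y^\alpha\le K\|C_j(A)\|_2$ for $j=1\colon m$ on
every cell in $D$.
\item There is a constant $L>0$ such that
$\rho\bigl(\sigma(A(x)),\sigma(A(x'))\bigr)\le L\,d(x,x')$ for all $x,x'\in D$.
\item The singular values of $A(x)$ are accurately computable on $D$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b):
By \eqref{lower0} and \eqref{compound}, $\|C_j(A)\|_2$ changes by a bounded factor
when the gaps move by $\rho$-distance at most $u/3$.
Apply Lemma~\ref{lem.coeff} to $g(t)=\sum_\alpha M_{j\alpha}y^\alpha t^\alpha$.

(b)$\Rightarrow$(c):
If $d(x,x')=\gamma<\infty$ and $\nu$ bounds the degrees of the minors then
\[
  \|C_j(A(x'))-C_j(A(x))\|_2\le K(\eu^{\nu\gamma}-1)\|C_j(A(x))\|_2 .
\]
For small $\gamma$ the products \eqref{compound} therefore move by $\rho$-distance
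$O(\gamma)$. So the rank is unchanged, and the nonzero singular values, being
quotients of these products, also move by $O(\gamma)$.
For larger $\gamma$, subdivide the segment from $\log y$ to $\log y'$.

Corollary~\ref{cor.uc} shows that (c) implies (d), and (d) clearly implies (a).
\end{proof}

\subsection{Products of Bidiagonal Matrices}

Let $A=B_1B_2\cdots B_k$, where each $B_i\in\R^{m\times m}$ is upper or lower
bidiagonal. We prescribe a sign ($+$, $-$, or $0$) for every entry of every factor.
The nonzero entries are the inputs, so $D$ is an open orthant.
Higham \cite{high23} exploits the identity $|A|=|B_1|\cdots|B_k|$, which holds for
nonnegative factors and for factors with a checkerboard sign pattern.
The same identity for all the compounds is exactly what the singular values require.

\begin{theorem}\label{thm.bidiag}
The singular values of $A=B_1B_2\cdots B_k$ are accurately computable on $D$ if and
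only if
\begin{equation}\label{nocancel-minors}
  |C_j(A)|=|C_j(B_1)|\,|C_j(B_2)|\cdots|C_j(B_k)|,\qquad j=1\colon m,
\end{equation}
on $D$, where absolute values are taken entrywise.
\end{theorem}

\begin{proof}
A minor of a bidiagonal matrix is either identically zero or a single product of
entries \cite{degr93}, and that product determines the rows and columns of the
minor. By the Binet--Cauchy formula, a minor of $A$ of order $j$ is
\begin{equation}\label{bc}
  g=\det A(I,J)=\sum_{I=I_0,I_1,\dots,I_k=J}\ \prod_{i=1}^k\det B_i(I_{i-1},I_i).
\end{equation}
Its nonzero terms are thus distinct squarefree monomials with $j$ variables from
each factor.
No two of them differ in just one variable, because the contributions of all the
factors but $B_i$ determine $I_{i-1}$ and $I_i$.
Condition \eqref{nocancel-minors} says that in each minor all terms have the same
sign on $D$.

If this is so then, on each cell, every minor has coefficients of one sign in the
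gaps. Hence $\sum_\alpha|M_{j\alpha}|y^\alpha=|C_j(A)|$, and
Theorem~\ref{thm.svd}(b) holds by equivalence of norms.

Suppose instead that \eqref{bc} has terms of both signs, so that $k\ge2$.
Any term can be made dominant by making the variables outside it small, so $g$
takes both signs on $D$.
We claim that $g$ has a zero $x$ in an open cell.
If not, it has opposite signs on two adjacent open cells, so it vanishes on their
common wall and is divisible by some $x_a\pm x_b$.
As $g$ has degree at most one in each variable, the cofactor involves neither $x_a$
nor $x_b$. Then two terms of $g$ differ in just one variable, which is impossible.

Choose $x'$ in the same cell with $g(x')\ne0$, differing from $x$ only in variables
that occur in $g$.
Form $x_\epsilon$ and $x'_\epsilon$ by multiplying by $\epsilon>0$ the rows of
$B_1$ outside $I$ and the columns of $B_k$ outside $J$.
The scaled variables do not occur in $g$.
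A basic form involving only scaled variables has the same value at $x_\epsilon$ and
$x'_\epsilon$. As $\epsilon\to0$, every other basic form tends, up to sign, to a
basic form in the unscaled variables, which is nonzero on the open cell.
Hence $d(x_\epsilon,x'_\epsilon)$ is bounded for small $\epsilon$.
But every entry of $C_j(A)$ other than $g$ tends to zero, so by \eqref{compound}
the product $\sigma_1\cdots\sigma_j$ tends to $0$ at $x_\epsilon$ and to
$|g(x')|>0$ at $x'_\epsilon$. Thus Theorem~\ref{thm.svd}(c) fails.
\end{proof}

Condition \eqref{nocancel-minors} holds for a single bidiagonal matrix and for
nonnegative factors, where efficient accurate algorithms are due to Demmel and
Kahan \cite{deka90} and Koev \cite{koev05}. It fails for
\[
  A=\begin{bmatrix}x_1&x_2\\0&x_3\end{bmatrix}
    \begin{bmatrix}x_4&-x_5\\0&x_6\end{bmatrix},\qquad x>0,
\]
since $a_{12}=x_2x_6-x_1x_5$.
Higham \cite[sec.~2]{high23} uses this sign pattern to show that the singular
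values of a bidiagonal product can be sensitive to relative changes in the entries.
Such sensitivity does not by itself prevent accurate computation from exact data,
as $x_1-x_2$ shows, and here the determinant is a monomial.
Nevertheless, by Theorems~\ref{thm.svd} and~\ref{thm.bidiag}, no algorithm in the
model, at any fixed precision, can guarantee even the orders of magnitude of these
singular values for all $x>0$.

\end{document}
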